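\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the sharp stability threshold for sine-Gordon breathers and multi-solitons}
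\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that breathers of the sine-Gordon (SG) equation are orbitally stable in $H^s\times H^{s-1}$ if and only if $s\ge\frac12$. The same holds for every multi-soliton, with any number of kinks, antikinks and breathers, and with spectral parameters of any multiplicity. For $s\ge\frac12$, a solution starting at a small distance $\eta$ from a multi-soliton stays for all time within $O(\eta)$ of one fixed multi-soliton. For $s<\frac12$, arbitrarily small smooth perturbations move arbitrarily far away. Finally, we prove the two spectral assumptions under which Alejo, Mu\~noz and Palacios obtained the $H^2\times H^1$ stability of SG breathers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sine-Gordon breathers are known to be stable in the energy space. We answer two questions which that result leaves open: how rough a perturbation can be before stability is lost, and whether arbitrary superpositions of breathers and kinks are stable as well. The method also describes the spectrum of the linearized operator that appears in the variational approach to breathers.

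\subsection{Setting of the problem}
We consider real solutions of
\begin{equation}\label{SG}
u_{tt}-u_{xx}+\sin u=0,\qquad (t,x)\in\R^2 .
\end{equation}
We write $\vec u=(u,u_t)$, $q_u=u_x+u_t$, $X^s=H^s(\R)\times H^{s-1}(\R)$ and $X^\infty=\bigcap_sX^s$. Among the conserved quantities are
\begin{gather*}
E[\vec u]=\int\tfrac12(u_x^2+u_t^2)+1-\cos u,\qquad P[\vec u]=\tfrac12\int u_xu_t,\\
F[\vec u]=\int\tfrac12(u_{xx}^2+u_{tx}^2)-\tfrac1{32}(u_t^4+u_x^4)-\tfrac3{16}u_t^2u_x^2+\tfrac58u_x^2\cos u+\tfrac18(\sin^2u+u_t^2\cos u).
\end{gather*}

An \emph{$N$-soliton} $S$ is a solution obtained from zero by a Darboux transformation of degree $N$; see Definition \ref{D:sol}. It has a \emph{spectrum} $\mu_1,\dots,\mu_N$ in $\HH=\{\re\mu>0\}$, invariant under conjugation, which we encode by
\[
d_S(\mu)=\prod_{j=1}^N\frac{\mu-\mu_j}{\mu+\mu_j}.
\]
A real $\mu_j$ corresponds to a kink or an antikink, and a conjugate pair to a breather. Repeated values are allowed and give the multiple-pole solutions.

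If $S$ is an $N$-soliton, then $z=u-S$ solves $z_{tt}-z_{xx}+z=z-\sin(S+z)+\sin S$, and the right side is globally Lipschitz on $L^2$. By the standard iteration, \eqref{SG} is therefore globally well posed in $\vec S+X^0$. Higher regularity persists, and the speed of propagation is at most one.

\subsection{SG breathers and their stability}
Let $|v|<1$, $\gamma=(1-v^2)^{-1/2}$, $0<\beta<\gamma$ and $\alpha=\sqrt{\gamma^2-\beta^2}$. The breather \cite{La} is
\begin{equation}\label{B}
B_{\beta,v}(t,x;x_1,x_2)=4\arctan\Big(\frac\beta\alpha\,\frac{\cos(\alpha(t-vx+x_1))}{\cosh(\beta(x-vt+x_2))}\Big).
\end{equation}
In $\vec B$, the time derivative is always taken with $x_1,x_2$ frozen. Alejo, Mu\~noz and Palacios \cite{AMP} showed that $\vec B$ is a critical point of
\begin{equation}\label{H}
\cH=F+aE+bP,\qquad a=-\tfrac14+\beta^2+v^2(2\gamma^4-\gamma^2+\beta^2),\qquad b=4v(\gamma^4-\beta^2).
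\end{equation}
Let $\cL$ be the Hessian of $\cH$ at $\vec B$. It is self-adjoint on $L^2\times L^2$, with form domain $X^2$. The main theorem of \cite{AMP} states that $B$ is orbitally stable in $X^2$ under two hypotheses, which were tested numerically.
\begin{itemize}
\item {\bf Assumption 1.} The kernel of $\cL$ is the plane $\cK=\operatorname{span}\{\partial_{x_1}\vec B,\partial_{x_2}\vec B\}$, and the positive spectrum stays away from zero, uniformly in the shifts.
\item {\bf Assumption 2.} $\cL$ has exactly one negative eigenvalue. It is simple and stays away from zero, uniformly in the shifts.
\end{itemize}

Mu\~noz and Palacios \cite{MP} avoided these assumptions by means of B\"acklund transformations. They proved that the breather, the 2-kink and the kink-antikink are orbitally stable in the energy space $X^1$. To our knowledge this is the best result for SG breathers without decay hypotheses. The kink had been treated in \cite{HPW,HW}. In weighted spaces, asymptotic stability is known for multi-solitons \cite{CLL}; for the kink see also \cite{LS,KY,CL}. Stability below the energy space is mentioned as likely in \cite{MP}, and a remark in the arXiv version of \cite{AM} asserts it, without proof, in $X^0$.

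\subsection{Main results}

\begin{thm}[Main Theorem]\label{MT}
Let $s\ge\frac12$, $N\ge0$, and let $K_0\subset\HH$ be compact. There are $\eta_0,C_0>0$, depending only on $s,N,K_0$, with the following property. Let $S$ be an $N$-soliton with spectrum in $K_0$, and let $u$ solve \eqref{SG} with $\eta:=\|\vec u(0)-\vec S(0)\|_{X^s}\le\eta_0$. Then there is an $N$-soliton $S'$ such that
\begin{equation}\label{main}
\sup_{t\in\R}\|\vec u(t)-\vec S'(t)\|_{X^s}\le C_0\eta,\qquad \sup_{\HH}|d_{S'}-d_S|\le C_0\eta .
\end{equation}
\end{thm}

Here $S'$ is an exact solution, so no modulation is involved. The constants do not depend on the positions of the solitons or on the distances between the $\mu_j$. For breathers we obtain the following.

\begin{cor}\label{C:B}
Let $s\ge\frac12$ and fix $\beta,v$. There are $\eta_0,C_0>0$ such that, if a solution $u$ satisfies $\eta:=\|\vec u(0)-\vec B_{\beta,v}(0,\cdot\,;x_1,x_2)\|_{X^s}\le\eta_0$, then
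\[
\sup_{t\in\R}\|\vec u(t)-\vec B_{\beta,v}(t,\cdot\,;x_1(t),x_2(t))\|_{X^s}\le C_0\eta
\]
for some affine functions $x_1(t),x_2(t)$ with slopes at most $C_0\eta$ in absolute value.
\end{cor}

The case $s=2$ is the conclusion of \cite{AMP}, and $s=1$ is the breather theorem of \cite{MP}. The range of $s$ is optimal.

\begin{thm}\label{T:inst}
Let $s<\frac12$, let $S$ be an $N$-soliton with $N\ge0$, and let $\eta,\Gamma>0$. There are $\vec z\in C_c^\infty\times C_c^\infty$ with $\|\vec z\|_{X^s}<\eta$, and $T>0$, such that the solution with data $\vec S(0)+\vec z$ satisfies
\[
\|u(T)-\phi\|_{H^s}>\Gamma\quad\text{for every $\phi$ with}\quad\int\tfrac12\phi_x^2+1-\cos\phi\le\Gamma .
\]
\end{thm}

The $N$-solitons with spectrum in a compact set have bounded energy (Lemma \ref{L:bdd}). Hence no modulation of the parameters restores stability below $\frac12$. In particular, breathers are unstable in $X^0$.

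Our last result solves a problem posed in \cite{AMP}.

\begin{thm}\label{T:spec}
Assumptions 1 and 2 hold for every SG breather.
\end{thm}

\begin{rem}
The proof of Theorem \ref{MT} removes the solitons, controls the small solution that remains, and puts the solitons back. This scheme comes from \cite{MV,MiP,HW,AM}. The form of the statement follows the theorem of Koch and Tataru \cite{KT2} for cubic NLS and mKdV in $H^s$, $s>-\frac12$, which also allows multiplicities. See \cite{KV} for KdV. The control of Sobolev norms by a one-parameter family of conserved quantities is due to \cite{KT1,KVZ}, and Darboux transformations as factorizations of matrix functions are classical \cite{ZS,TU}.

Two points are specific to our proof. First, $q_u$ plays the role of the mKdV potential, so $s=\frac12$ corresponds to the critical exponent $-\frac12$, which \cite{KT1,KT2,KVZ} exclude. We reach it by comparing a nonnegative conserved density with its quadratic part through a scale invariant inequality. Second, we perturb the Darboux matrix on an annulus around the spectrum, where multiplicities are invisible.
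\end{rem}

\begin{rem}
We claim no uniformity as the spectrum approaches $i\R$ or $\infty$. We do not address asymptotic stability, or the periodic mKdV breathers of \cite{AMP}.
\end{rem}

\subsection{Organization of this paper}
Section \ref{S:zero} treats small solutions. Section \ref{S:dar} introduces Darboux transformations and their estimates. Theorem \ref{MT} and Corollary \ref{C:B} are proved in Section \ref{S:main}, Theorem \ref{T:inst} in Section \ref{S:inst}, and Theorem \ref{T:spec} in Section \ref{S:spec}.

\section{Stability of the zero solution}\label{S:zero}

\begin{prop}\label{P:zero}
For each $s\ge\frac12$ there is $\delta_s>0$ such that every solution $y$ with $\vec y(0)\in X^\infty$ and $\|\vec y(0)\|_{X^{1/2}}\le\delta_s$ satisfies $\sup_t\|\vec y(t)\|_{X^s}\lesssim_s\|\vec y(0)\|_{X^s}$.
\end{prop}

\subsection{Preliminaries}
In this section $C$ denotes absolute constants. For $L>0$ let $\|f\|_{(L)}^2=\int(L+|\xi|)|\hat f|^2$. For $2\le r<\infty$, the Hausdorff--Young and H\"older inequalities give
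\begin{equation}\label{GN}
L^{1/r}\|f\|_{L^r}\le C\sqrt r\,\|f\|_{(L)},\qquad \|f\|_{L^r}^r\lesssim_r\|f\|_{L^2}^2\|f\|_{\dot H^{1/2}}^{r-2}.
\end{equation}
The second bound is the first with $L=\|f\|^2_{\dot H^{1/2}}/\|f\|_{L^2}^2$.

Put $g(f)=f-\sin f$. Summing power series with \eqref{GN}, we see that $f\mapsto g(f)\in L^2$ and $f\mapsto1-\cos f\in L^1$ are entire on complex $H^{1/2}$, and that
\begin{equation}\label{entire}
L^{1/2}\|g(f)\|_{L^2}\le C\|f\|_{(L)}^3,\qquad L\|1-\cos f\|_{L^1}\le C\|f\|_{(L)}^2\qquad\text{if }\|f\|_{(L)}\le1 .
\end{equation}
For $\vec y=(y_0,y_1)$ we set $\omega(\xi)=(1+\xi^2)|\hat y_0|^2+|\hat y_1|^2$, so that $\|\vec y\|_{X^s}^2=\int\langle\xi\rangle^{2s-2}\omega$. Throughout the paper,
\[
\kappa=\tfrac12(\mu+\mu^{-1}),\qquad \nu=\tfrac12(\mu-\mu^{-1}).
\]

\subsection{A family of conservation laws}
Let $\mu$ be real with $|\mu|\ge1$, so that $\kappa$ determines $\mu$. Consider
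\begin{equation}\label{BT}
2p_x+\mu\sin p+\mu^{-1}\sin m=q,\qquad m:=p-y_0,\quad q:=\partial_xy_0+y_1 .
\end{equation}
This is the spatial half of the B\"acklund transformation from $y_0$ to $p+m$. Define
\begin{equation}\label{rho}
\rho=\mu(1-\cos p)+\mu^{-1}(1-\cos m),\qquad I_\mu[\vec y]=\int\rho,\qquad \cE_\kappa[\vec y]=I_\mu[y_0,y_1]+I_\mu[-y_0,y_1].
\end{equation}

\begin{lem}\label{L:cons}
There is $\delta_0>0$, independent of $\mu$, such that \eqref{BT} has a unique solution that is small in $\|\cdot\|_{(|\mu|)}$ for each complex $\vec y$ in the ball $\|\vec y\|_{X^{1/2}}<\delta_0$. Moreover:
\begin{enumerate}
\item $\cE_\kappa$ is holomorphic on this ball and $|\cE_\kappa|\le C$.
\item For real $\vec y$ its quadratic part is $\cE^{(2)}_\kappa=\frac12\int\frac{\kappa\,\omega}{\xi^2+\kappa^2}d\xi$. If $\kappa\ge1$, then $\cE_\kappa=(1+O(\|\vec y\|_{X^{1/2}}^2))\cE_\kappa^{(2)}$, uniformly in $\kappa$.
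\item $\cE_\kappa$ is conserved by real $X^\infty$ solutions of \eqref{SG} while they stay in the ball.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L=|\mu|$, $\delta=\|\vec y\|_{X^{1/2}}$ and $T_\kappa=(\partial_x+\kappa)^{-1}$. Equation \eqref{BT} reads
\begin{equation}\label{fix}
p=\tfrac12T_\kappa\big(q+\mu^{-1}y_0+\mu g(p)+\mu^{-1}g(m)\big).
\end{equation}
The symbol of $T_\kappa$ is $O((L+|\xi|)^{-1})$, so $\|T_\kappa f\|_{(L)}\le C\min(\|f\|_{H^{-1/2}},L^{-1/2}\|f\|_{L^2})$. Apply \eqref{entire} to $p$ with parameter $L$, and to $m$ with parameter $1$. Together with Cauchy's estimates, this shows that \eqref{fix} is a contraction on a ball $\|p\|_{(L)}\le C\delta_0$. The fixed point is holomorphic in $\vec y$ and satisfies $\|p\|_{(L)}+\|m\|_{(1)}\le C\delta$. Now (1) follows from \eqref{entire}.

The linear parts of $p$ and $m$ are given by
\[
\hat p^{(1)}=\frac{\hat y_1+(i\xi+\mu^{-1})\hat y_0}{2(\kappa+i\xi)},\qquad \hat m^{(1)}=\frac{\hat y_1-(i\xi+\mu)\hat y_0}{2(\kappa+i\xi)}.
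\]
Inserting them in $I_\mu^{(2)}=\frac12\int\mu(p^{(1)})^2+\mu^{-1}(m^{(1)})^2$ gives the formula in (2), because the mixed terms cancel in $\cE_\kappa$.

Let $\vec y$ be real, $\mu\ge1$, and $n^2=\mu\|p\|_{L^2}^2+\mu^{-1}\|m\|_{L^2}^2$. Both $p$ and $m$ are $O(\delta)$ in $\dot H^{1/2}$. So \eqref{GN} with $r=4$ gives $I_\mu=\frac12n^2(1+O(\delta^2))$. With $r=6$ it gives
\[
\mu^{1/2}\|p-p^{(1)}\|_{L^2}\le C\mu^{1/2}\|g(p)\|_{L^2}+C\mu^{-3/2}\|g(m)\|_{L^2}\le C\delta^2n .
\]
Since $m-m^{(1)}=p-p^{(1)}$, also $I^{(2)}_\mu=\frac12n^2(1+O(\delta^2))$. This proves (2).

Let $y$ be an $X^\infty$ solution. By holomorphy and \eqref{BT}, $p$ is $C^1$ in time with values in $H^1$. Put $e=p_t-p_x-\mu^{-1}\sin m\in L^2$. Then \eqref{BT} gives $m_t+m_x=e-\mu\sin p$. Apply $\partial_t-\partial_x$ to \eqref{BT} and use $q_t-q_x=-\sin y=-\sin(p-m)$. The result is
\[
2e_x=-(\mu\cos p+\mu^{-1}\cos m)\,e .
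\]
The bracket tends to $2\kappa\ne0$ as $|x|\to\infty$, so the only $L^2$ solution is $e=0$. Hence
\[
\mu(\partial_t-\partial_x)(1-\cos p)=\sin p\sin m=-\mu^{-1}(\partial_t+\partial_x)(1-\cos m),
\]
and $I_\mu[\vec y]$ is conserved. The same argument for the solution $-y(-t,x)$ handles the other term of $\cE_\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{P:zero}}
Below, $\kappa$ and $M$ are summed over $\{1,2,4,\dots\}$.

\emph{The case $s=\frac12$.} We have $\sum_\kappa\kappa/(\xi^2+\kappa^2)\simeq\langle\xi\rangle^{-1}$. By Lemma \ref{L:cons}, $\sum_\kappa\cE_\kappa\simeq\|\vec y\|_{X^{1/2}}^2$ on a small ball, and this sum is conserved there. A continuity argument concludes.

\emph{The case $s>\frac12$.} Let $\cE^{(n)}_\kappa$ be the symmetric $n$-linear form giving the $n$-th Taylor term of $\cE_\kappa$. Cauchy's estimates and polarization give
\begin{equation}\label{multi}
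|\cE_\kappa^{(n)}(f_1,\dots,f_n)|\le C^n\prod\|f_i\|_{X^{1/2}} .
\end{equation}
This form is the integral of an expression built from the $f_i$ by products and Fourier multipliers. We use two consequences, for $f_i$ with Fourier support in $[-M,M]$.
\begin{itemize}
\item[(a)] The form vanishes if $0$ is not in the sum of the Fourier supports.
\item[(b)] As a function of real $\kappa$ of either sign, the form extends holomorphically to $|\kappa|>2nM$, and \eqref{multi} still holds there.
\end{itemize}
To see (b), let $\Pi_L$ be the projection onto $|\xi|\le L$, and replace $T_\kappa$ by $T_\kappa\Pi_{nM}$ in \eqref{fix}. This does not change the Taylor terms of order at most $n$ on such $f_i$. For complex $|\kappa|>2nM$ the new symbol is $O((|\kappa|+|\xi|)^{-1})$, and $\mu=\kappa(1+\sqrt{1-\kappa^{-2}})$ is holomorphic with $|\mu|\simeq|\kappa|$. So the proof of Lemma \ref{L:cons}(1) applies, with holomorphic dependence on $\kappa$.

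Fix an integer $k\ge s$ and define $c_0,\dots,c_k$ by the partial fraction expansion
\[
\sum_{j=0}^k\frac{c_j}{1+4^{-j}\tau}=\frac{\tau^k}{\prod_{j=0}^k(1+4^{-j}\tau)} .
\]
Expanding at $\tau=0$ gives $\sum_jc_j4^{-jl}=0$ for $0\le l<k$. Consider the conserved quantities
\[
\mathcal F_\kappa=\kappa(\cE_\kappa-\cE_{-\kappa}),\qquad \cG_\kappa=\kappa^{-1}\sum_jc_j\mathcal F_{2^j\kappa}.
\]
Since $\mathcal F^{(2)}_\kappa=\int(1+\xi^2/\kappa^2)^{-1}\omega$, we have $\cG_\kappa^{(2)}\simeq_k\int\kappa\,\xi^{2k}(\xi^2+\kappa^2)^{-k-1}\omega$. Therefore
\begin{equation}\label{quad}
\|\vec y\|_{X^{1/2}}^2+\sum_\kappa\kappa^{2s-1}\cG^{(2)}_\kappa[\vec y]\simeq_s\|\vec y\|_{X^s}^2 .
\end{equation}

Let $n\ge3$, and let the $f_i$ have unit $X^{1/2}$ norm and Fourier support in $[-M,M]$. By (b), $\mathcal F^{(n)}_\kappa$ is even, holomorphic and $O(C^n|\kappa|)$ on $|\kappa|>2nM$. So it equals $\sum_{l\ge0}a_l\kappa^{-2l}$ with $|a_l|\le C^n(3nM)^{2l+1}$. The terms with $l<k$ cancel in $\cG_\kappa$. Using \eqref{multi} for $\kappa\le6nM$, we get $|\cG^{(n)}_\kappa|\lesssim_kC^n\min\{1,(nM/\kappa)^{2k+1}\}$. As $0<2s-1<2k+1$,
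\begin{equation}\label{sumk}
\sum_\kappa\kappa^{2s-1}|\cG_\kappa^{(n)}(f_1,\dots,f_n)|\lesssim_sC^n(nM)^{2s-1}.
\end{equation}

Now write
\[
\cG_\kappa^{(n)}[\vec y]=\cG_\kappa^{(n)}[\Pi_1\vec y]+\sum_{M\ge2}\big(\cG_\kappa^{(n)}[\Pi_M\vec y]-\cG_\kappa^{(n)}[\Pi_{M/2}\vec y]\big).
\]
Each difference is a sum of $n$ terms in which one argument is $(\Pi_M-\Pi_{M/2})\vec y$ and the others are $\Pi_M\vec y$ or $\Pi_{M/2}\vec y$. By (a), such a term vanishes when all the other arguments are replaced by $\Pi_{M/2n}\vec y$. So the difference is a sum of at most $n^2$ terms, each with two arguments of $X^{1/2}$ norm at most
\[
r_M=\|(1-\Pi_{M/2n})\vec y\|_{X^{1/2}} .
\]
Since $\sum_MM^{2s-1}r_M^2\lesssim_sn^{2s-1}\|\vec y\|_{X^s}^2$, estimate \eqref{sumk} yields
\[
\sum_{n\ge3}\sum_\kappa\kappa^{2s-1}|\cG_\kappa^{(n)}[\vec y]|\lesssim_s\sum_{n\ge3}n^{4s}C^n\|\vec y\|_{X^{1/2}}^{n-2}\|\vec y\|_{X^s}^2\lesssim_s\|\vec y\|_{X^{1/2}}\|\vec y\|_{X^s}^2
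\]
for small $\|\vec y\|_{X^{1/2}}$. By \eqref{quad}, the conserved quantity $\sum_\kappa(\cE_\kappa+\kappa^{2s-1}\cG_\kappa)$ is thus comparable to $\|\vec y\|_{X^s}^2$ on a small ball of $X^{1/2}$. The solution stays in that ball by the first case. \qed

\section{Darboux transformations}\label{S:dar}

\subsection{Preliminaries}
Let
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad R(\theta)=e^{\theta J},\qquad \Sigma(\theta)=R(\theta)\sigma ,
\]
so that $R(-\phi)\Sigma(\theta)R(\phi)=\Sigma(\theta-2\phi)$. The Lax pair of $u$ is
\begin{equation}\label{Lax}
\Psi_x=U_u\Psi,\quad\Psi_t=V_u\Psi,\qquad U_u=\frac\mu4\sigma+\frac{q_u}4J+\frac{\Sigma(u)}{4\mu},\quad V_u=\frac\mu4\sigma+\frac{q_u}4J-\frac{\Sigma(u)}{4\mu}.
\end{equation}
With an arbitrary function $q$ in place of $q_u$, this system is compatible for all $\mu$ exactly when $q=u_x+u_t$ and $u$ solves \eqref{SG}. Note that $U_u(-\mu)^T=-U_u(\mu)$, and likewise for $V_u$. For $u=0$, a solution is $\Psi^0=e^{\Theta\sigma/2}$ with $\Theta=\kappa x+\nu t$. A function $G(\mu)$ is called \emph{real} if $\overline{G(\bar\mu)}=G(\mu)$.

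Let $\cD_N$ be the set of real rational $2\times2$ matrices $D(\mu)$ without poles in $\overline\HH$ such that
\[
D(\infty)=I,\qquad D(-\mu)^TD(\mu)=I,\qquad \det D\text{ has $N$ zeros in }\HH .
\]
These zeros $\mu_j$ form the \emph{spectrum} of $D$. The matrix $D$ is unitary on $i\R$, so $|D|\le1$ on $\HH$ and $\det D=\prod\frac{\mu-\mu_j}{\mu+\mu_j}$. The adjugate $\adj D=(\det D)D^{-1}$ also belongs to $\cD_N$. We write $D_0=D|_{\mu=0}$, which is orthogonal with determinant $(-1)^N$. At infinity $D=I+\mu^{-1}D_1+O(\mu^{-2})$, with $D_1$ symmetric.

Let $\Omega_r=\{|\mu-1|<r|\mu+1|\}$. Fix $r<1$ with $K_0\subset\Omega_{r^4}$, and put
\[
K=\overline{\Omega_{r^3}},\qquad\Omega=\Omega_r,\qquad\cO=(\mathbb C\cup\{\infty\})\setminus\big(\overline{\Omega_{r^2}}\cup-\overline{\Omega_{r^2}}\big),\qquad\cN=\Omega\cap\cO .
\]
In the variable $(\mu-1)/(\mu+1)$, the set $\Omega$ is a disc and $\cO,\cN$ are annuli. The set $\cO$ contains $i\R\cup\{\infty\}$, and $\re\kappa\ge c>0$ on $\Omega$. Let $\cD_N(K)$ consist of the $D\in\cD_N$ with spectrum in $K$. For these, $D^{\pm1}$ are uniformly bounded on $\cO$, and $\cD_N(K)$ is compact by Montel's theorem. From now on, constants depend only on $s,N,K_0$.

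Let $\cA$ be the space of matrix functions of $x$ whose off-diagonal entries lie in $H^{s+1}$ and whose diagonal entries are bounded with derivative in $H^s$. Bounded functions with derivative in $H^s$ multiply $H^s$ and $H^{s+1}$. Hence $\cA$ is a Banach algebra with unit, and it embeds in $L^\infty$. For an open set $\mathcal U$, let $\cA(\mathcal U)$ be the algebra of bounded holomorphic maps $\mathcal U\to\cA$. We will also use the standard bound
\begin{equation}\label{comp}
\|R(f)-I\|_{H^s}\lesssim\|f\|_{H^s}\qquad\text{for real $f$ with }\|f\|_{H^s}\le1 .
\end{equation}
For $s\le1$ it holds because $R$ is Lipschitz. For $s>1$ it is Moser's estimate.

\subsection{Inner factors}

\begin{lem}\label{L:inner}
Let $G$ be real and holomorphic on $\Omega$, and let $\det G$ have exactly $N$ zeros there. There is a unique $D=\cI(G)\in\cD_N$, with spectrum in $\Omega$, such that $D^{-1}G$ is holomorphic and invertible on $\Omega$.
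\end{lem}

\begin{proof}
If $\det G(\mu_1)=0$, let $\Pi$ be the orthogonal projection onto a line orthogonal to the range of $G(\mu_1)$. Dividing $G$ on the left by $I-\Pi+\frac{\mu-\mu_1}{\mu+\bar\mu_1}\Pi$ keeps it holomorphic and removes one zero. After $N$ steps we obtain a product $D$ that is unitary on $i\R$ and equals $I$ at infinity.

If $\tilde D$ is another such matrix, then $D^{-1}\tilde D$ is holomorphic and invertible on $\overline\HH$ and unitary on $i\R$. By reflection and Liouville's theorem it equals $I$. This uniqueness does not use reality, so it also shows that $D$ is real.
\end{proof}

By uniqueness, for $\Lambda$ real, holomorphic and invertible on $\Omega$, and for a constant $\theta$,
\begin{equation}\label{rules}
\cI(G\Lambda)=\cI(G),\qquad\cI(\Lambda G)=\cI(\Lambda\,\cI(G)),\qquad\cI(R(\theta)G)=R(\theta)\cI(G)R(-\theta).
\end{equation}

\begin{lem}\label{L:RH}
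Let $Y\in\cA(\cN)$ be real and small. There is a real $Z\in\cA(\cO)$, depending analytically on $Y$, with $Z(\infty)=I$, $Z(-\mu)^TZ(\mu)=I$ and $\|Z-I\|_{\cA(\cO)}\lesssim\|Y\|_{\cA(\cN)}$, and with the following property for each $x$. If $D\in\cD_N(K)$, and $G$ is holomorphic on $\Omega$ with $G=D(I+Y)$ on $\cN$, then $\det G$ has $N$ zeros and $\cI(G)=DZ$. The same holds with constant matrices in place of $\cA$.
\end{lem}

\begin{proof}
Extend $Y$ to $-\cN$ by $I+Y(-\mu)=(I+Y(\mu))^{-T}$. By Laurent's decomposition, each $f\in\cA(\cN\cup-\cN)$ is uniquely the sum of an element $\mathcal Cf\in\cA(\cO)$ vanishing at $\infty$ and an element of $\cA(\Omega\cup-\Omega)$. The projection $\mathcal C$ is bounded. Solve $W=-\mathcal C((I+W)Y)$ by a Neumann series. Then $\Lambda=(I+W)(I+Y)$ extends to $\Omega\cup-\Omega$, where it is close to $I$ by the maximum principle. With $Z=(I+W)^{-1}$ we have $I+Y=Z\Lambda$.

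By Liouville's theorem, this factorization into invertible factors with $Z(\infty)=I$ is unique. So $Z$ inherits the two symmetries of $I+Y$. Finally, $DZ=G\Lambda^{-1}$ is holomorphic on $\Omega\cup\cO$. By its symmetry it is meromorphic on the sphere, hence rational. Its determinant has no zeros in $\cO$, and it has $N$ zeros in $\Omega$ by Rouch\'e's theorem.
\end{proof}

\subsection{Multi-solitons}

\begin{defn}\label{D:sol}
For smooth solutions $u,\tilde u$ of \eqref{SG} and a smooth map $D:\R^2\to\cD_N$, we write $u\xrightarrow{D}\tilde u$ if
\begin{equation}\label{dress}
D_x=U_uD-DU_{\tilde u},\qquad D_t=V_uD-DV_{\tilde u}.
\end{equation}
A solution $S$ is an \emph{$N$-soliton} if $0\xrightarrow{D}S$ for some such $D$. Its spectrum is that of $D$, so $d_S=\det D$.
\end{defn}

The matrices in \eqref{Lax} are traceless, so $\det D$ does not depend on $(t,x)$. Hence $u\xrightarrow{D}\tilde u$ implies $\tilde u\xrightarrow{\adj D}u$. Expanding \eqref{dress} at $\mu=0$ and $\mu=\infty$, and using $[\sigma,D_1]=-2(D_1)_{12}J$, we get
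\begin{equation}\label{read}
\Sigma(\tilde u)=D_0^T\Sigma(u)D_0,\qquad q_{\tilde u}=q_u-2(D_1)_{12}.
\end{equation}

\begin{lem}\label{L:dar}
Let $u$ be a smooth solution. Let $\Psi$ be a real solution of \eqref{Lax}, holomorphic on $\Omega$, whose determinant has $N$ zeros, all in $K$. Put $D=\cI(\Psi)$. Then $u\xrightarrow{D}\tilde u$ for a solution $\tilde u$, unique modulo $2\pi$.
\end{lem}

\begin{proof}
Near a point $(t_0,x_0)$ we have $D=\cI(\Phi D(t_0,x_0))$, where $\Phi$ solves \eqref{Lax} and equals $I$ at that point. So $D$ is smooth by Lemma \ref{L:RH}.

Let $\Lambda=D^{-1}\Psi$. The rational matrix $\tilde U=D^{-1}U_uD-D^{-1}D_x=\Lambda_x\Lambda^{-1}$ has no poles in $\Omega$. It satisfies $\tilde U(-\mu)^T=-\tilde U(\mu)$, so its only poles are $0$ and $\infty$. Expanding there shows that $\tilde U$ has the form \eqref{Lax}, with coefficients given by \eqref{read}. The same holds for $\Lambda_t\Lambda^{-1}$. The new system has the invertible solution $\Lambda$, so it is compatible and $\tilde u$ solves \eqref{SG}.
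\end{proof}

Thus the $N$-solitons with spectrum in $K$ are exactly those given by $D=\cI(\Psi^0C(\mu))$, with $C$ real and holomorphic and with $\det C$ having $N$ zeros, all in $K$. The familiar ones come from
\[
C=\begin{pmatrix}\prod(\mu-\mu_j)&c(\mu)\\0&1\end{pmatrix},
\]
where the real polynomial $c$ carries the norming constants. For $N=1$, \eqref{read} gives the kink or antikink $4\arctan(c^{-1}e^{-\Theta(\mu_1)})$.

\begin{lem}\label{L:br}
Let $\mu_1=(1-v)(\beta+i\alpha)$. Modulo $2\pi$, the $2$-solitons with spectrum $\{\mu_1,\bar\mu_1\}$ are zero and the breathers \eqref{B}. For a breather, the range of $D(t,x,\mu_1)$ is spanned by $(e^\Xi,1)^T$, where
\[
\Xi=\beta(x-vt+x_2)+i\alpha(t-vx+x_1)-i\pi/2 .
\]
\end{lem}

\begin{proof}
We have $\Theta(\mu_1)=\beta(x-vt)+i\alpha(t-vx)$. The range of $D(\mu_1)$ is the image under $\Psi^0$ of the range of $C(\mu_1)$, which is an arbitrary line. So it is either a fixed coordinate axis or of the stated form. Let $\ell$ be a unit vector in it, and write $\ell^*J\ell=in$. Then $n=0$ in the first case, and $n=\sin\im\Xi/\cosh\re\Xi$ in the second.

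By the proof of Lemma \ref{L:inner},
\[
(\mu+\mu_1)(\mu+\bar\mu_1)D=\mu^2I+\mu Q+|\mu_1|^2R(\vartheta)
\]
with $Q$ and $\vartheta$ real. The symmetry of $D$ makes $Q$ symmetric and traceless. The relation $\adj D(\mu_1)\ell=0$ reads $(\mu_1+\bar\mu_1R(-\vartheta))\ell=Q\ell$. Multiply by $\ell^*$ and take imaginary parts:
\[
\alpha(1-\cos\vartheta)=\beta n\sin\vartheta .
\]
If $R(\vartheta)=I$, then $\ell$ spans an eigenspace of $Q$, so $n=0$. In all cases, therefore, $\tan(\vartheta/2)=\beta n/\alpha$. By \eqref{read}, $S=-2\vartheta$ modulo $2\pi$, which is zero or \eqref{B}.
\end{proof}

The map $(\beta,v)\mapsto\mu_1$ is a diffeomorphism onto the open first quadrant.

\subsection{Three estimates}
In the next three lemmas the time is fixed.

\begin{lem}\label{L:bdd}
Let $u\xrightarrow{D}\tilde u$ with $D\in\cD_N(K)$, and assume that $q_u$ and $\Sigma(u)-\sigma$ lie in $H^\infty$. Then the same holds for $\tilde u$, and $D^{\pm1}\in\cA(\cO)$. The bounds depend only on $N$, $K$, the regularity considered, and the corresponding norms for $u$. In particular, they are uniform over all $N$-solitons with spectrum in $K$ and over all times.
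\end{lem}

\begin{proof}
Let $W_u=U_u-\frac\kappa2\sigma$. The $(1,1)$ entry of the coefficient of $\mu^{-1}$ in \eqref{dress}, together with \eqref{read}, gives
\[
\partial_x(D_1)_{11}=\tfrac18(q_{\tilde u}^2-q_u^2)+\tfrac14(\cos u-\cos\tilde u).
\]
Since $D_1$ is bounded, this controls $\int q_{\tilde u}^2+1-\cos\tilde u$. So it controls $W_{\tilde u}$ in $L^2$, uniformly on $\pm\cN$.

We continue by induction on $k\ge0$, using
\[
D_x-\tfrac\kappa2[\sigma,D]=W_uD-DW_{\tilde u}.
\]
Suppose that $W_{\tilde u}\in H^k$ and, if $k\ge1$, that $D_x\in H^{k-1}$, uniformly on $\pm\cN$. Then the right side is in $H^k$. The off-diagonal entries of $D$ are bounded and $|\re\kappa|\ge c$, so they are in $H^{k+1}$. Hence $D_x\in H^k$. Cauchy's formula extends these bounds to $\cO$, and thus to $D_0$ and $D_1$. By \eqref{read},
\[
\Sigma(\tilde u)-\sigma=D_0^T(\Sigma(u)-\sigma)D_0+D_0^T[\sigma,D_0]
\]
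and $q_{\tilde u}$ lie in $H^{k+1}$. This closes the induction. Finally, $D^{-1}(\mu)=D(-\mu)^T$.
\end{proof}

The next lemma constructs Jost solutions. The rotation $R(h)$ absorbs the rough part of the potential. For $s=\frac12$ it need not be uniformly close to $I$.

\begin{lem}\label{L:jost}
Let $S\xrightarrow{A}0$ with $A\in\cD_N(K)$. Let $\vec u-\vec S\in X^\infty$, with $\ve=\|\vec u-\vec S\|_{X^s}$ small. Put $h=\frac14(1+\partial_x)^{-1}(q_u-q_S)$, so that $\|h\|_{H^s}\lesssim\ve$. There is a real $M$ with $\|M-I\|_{\cA(\cN)}\lesssim\ve$ such that $R(h)AM\Psi^0$ solves $\Psi_x=U_u\Psi$ and
\[
Me_1\to e_1\quad(x\to-\infty),\qquad Me_2\to e_2\quad(x\to+\infty).
\]
Each column of $M$ is determined by the equation and its limit. If $S=0$ and $A=I$, then $\cN$ can be replaced by $\Omega$.
\end{lem}

\begin{proof}
Since $\frac14q_u-h_x=\frac14q_S+h$, the equation for $M$ is $M_x=\frac\kappa2[\sigma,M]+WM$, where
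\[
W=A^{-1}\Big(\frac\mu4(R(-2h)-I)\sigma+\frac1{4\mu}(R(u-S-2h)-I)\Sigma(S)+hJ\Big)A .
\]
Let $\mathcal M$ be the space of matrices with entries in $H^s$ and diagonal entries also in $L^1$. Multiplication by $\cA$ on either side is bounded on $\mathcal M$. By \eqref{comp} and $1-\cos f\le f^2$, we have $\|R(f)-I\|_{\mathcal M}\lesssim\|f\|_{H^s}$ for small real $f$. By Lemma \ref{L:bdd}, $A^{\pm1}$ and $\Sigma(S)$ are bounded in $\cA$. Hence $\|W\|_{\mathcal M}\lesssim\ve$ on $\cN$, and on $\Omega$ if $A=I$.

We solve $M=I+\mathcal T(WM)$, where
\[
\mathcal Tf=\begin{pmatrix}\int_{-\infty}^xf_{11}&(\partial_x-\kappa)^{-1}f_{12}\\[2pt](\partial_x+\kappa)^{-1}f_{21}&-\int_x^\infty f_{22}\end{pmatrix}.
\]
The operator $\mathcal T:\mathcal M\to\cA$ is bounded and holomorphic in $\mu\in\Omega$. A Neumann series therefore gives $M$.

If $n$ is another candidate for the first column, then $e^{\kappa x}\det(n,Me_1)$ is constant, because $W$ is traceless. It tends to zero as $x\to-\infty$. So $n$ is a multiple of $Me_1$, and the limit forces $n=Me_1$. The second column is treated in the same way.
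\end{proof}

\begin{lem}\label{L:comp}
Let $u^\circ\xrightarrow{D^\circ}\tilde u^\circ$ and $u\xrightarrow{D}\tilde u$, with $\|D^\circ\|_{\cA(\cO)}\lesssim1$. Assume that $D=R(h)D^\circ ZR(-h)$, with $h$ real and smooth and $Z$ as in Lemma \ref{L:RH}. Assume also that
\[
\ve:=\|\vec u-\vec u^\circ\|_{X^s}+\|h\|_{H^s}+\|Z-I\|_{\cA(\cO)}
\]
is small. Then $\|\vec{\tilde u}-\vec{\tilde u}^\circ-(2\pi k,0)\|_{X^s}\lesssim\ve$ for some integer $k$.
\end{lem}

\begin{proof}
The matrix $Z|_{\mu=0}$ is orthogonal and uniformly close to $I$. So it equals $R(\vartheta)$ with $\|\vartheta\|_{H^s}\lesssim\ve$. Let $\iota=(-1)^N$. Since $R(\theta)D_0^\circ=D_0^\circ R(\iota\theta)$, we have $D_0=D_0^\circ R(\phi)$ with $\phi=(\iota-1)h+\vartheta$. Then \eqref{read} gives
\[
\tilde u-\tilde u^\circ=\iota(u-u^\circ)-2\phi+2\pi k,
\]
which is the estimate for the first component.

Next, $D_1=R(h)(D_1^\circ+Z_1)R(-h)$, where $Z_1$ is the coefficient of $\mu^{-1}$ in $Z$ and $\|Z_1\|_{\cA}\lesssim\ve$. By \eqref{comp}, $\|(D_1-D_1^\circ)_{12}\|_{H^s}\lesssim\ve$. Now \eqref{read} gives $\|q_{\tilde u}-q_{\tilde u^\circ}\|_{H^{s-1}}\lesssim\ve$.
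\end{proof}

\section{Proof of the Main Theorem}\label{S:main}

Let $S\xrightarrow{A}0$, with $A$ of spectrum in $K_0$. In Steps 1 and 2 we assume that $\vec u(0)-\vec S(0)$ is smooth and supported in some interval $[-L,L]$. No estimate will depend on $L$.

\medskip
\emph{Step 1: removing the solitons.} The matrix $A\Psi^0$ solves the Lax pair of $S$. Let $\Psi$ be the solution of the Lax pair of $u$ whose first column agrees with that of $A\Psi^0$ at $(t,x)=(0,-L)$, and whose second column agrees with that of $A\Psi^0$ at $(0,L)$. It is real and holomorphic on $\HH$. At $t=0$ the first columns agree for all $x\le-L$, and the second columns for all $x\ge L$. By the uniqueness in Lemma \ref{L:jost}, $\Psi=R(h)AM\Psi^0$ on $\cN$ at $t=0$.

Apply Lemma \ref{L:RH} to $G=R(-h)\Psi(\Psi^0)^{-1}$ and $Y=M-I$. By \eqref{rules}, $D:=\cI(\Psi)$ satisfies
\begin{equation}\label{step1}
D=R(h)AZR(-h)\quad\text{at }t=0,\qquad\|h\|_{H^s}+\|Z-I\|_{\cA(\cO)}\lesssim\eta .
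\end{equation}
In particular $|\det D-d_S|\lesssim\eta$ on $i\R$, and hence on $\HH$. As $|d_S|\ge c$ on $\HH\setminus K$, we get $D\in\cD_N(K)$ for small $\eta$.

Lemma \ref{L:dar} gives a solution $y$ with $u\xrightarrow{D}y$. Lemma \ref{L:comp} compares it with $S\xrightarrow{A}0$. After adding a multiple of $2\pi$ to $y$, we obtain $\|\vec y(0)\|_{X^s}\lesssim\eta$. By Lemma \ref{L:bdd}, $\vec y(0)\in X^\infty$. Smooth solutions are determined by their data, so Proposition \ref{P:zero} gives
\begin{equation}\label{small}
\sup_t\|\vec y(t)\|_{X^s}\lesssim\|\vec y(0)\|_{X^s}\lesssim\eta .
\end{equation}

\medskip
\emph{Step 2: adding them back.} At each time apply Lemma \ref{L:jost} to $\vec y(t)$, with $S=0$ and $A=I$. Call the resulting functions $\tilde h$ and $\tilde M$. The matrix $\Psi^y=R(\tilde h)\tilde M\Psi^0$ is holomorphic and invertible on $\Omega$.

We claim that $\Psi^y$ also solves the time equation. Let $\psi$ solve the Lax pair of $y$ and agree with $\Psi^ye_1$ at $t=0$. Then $n=e^{-\Theta/2}\psi$ satisfies $n_t=(V_y-\frac\nu2)n$. Moreover $V_y\to\frac\nu2\sigma$ as $|x|\to\infty$, locally uniformly in $t$. So the limit $n\to e_1$ as $x\to-\infty$ persists for all $t$, and $\psi=\Psi^ye_1$ by uniqueness. The second column is analogous.

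Let $\Phi$ solve the Lax pair of $u$, with $\Phi(0,0)=I$. Since $y\xrightarrow{\adj D}u$, the matrix $(\adj D)\Phi$ solves the Lax pair of $y$. Hence
\[
(\adj D)\Phi=\Psi^yC(\mu),
\]
where $C$ is real, holomorphic on $\Omega$ and independent of $(t,x)$. The zeros of $\det C$ are those of $\det D$. Define $D'=\cI(\Psi^0C)$, and let $S'$ be given by $0\xrightarrow{D'}S'$. This is an $N$-soliton with $d_{S'}=\det D$, which proves the second estimate in \eqref{main}.

By \eqref{rules},
\[
\adj D=\cI(\Psi^yC)=R(\tilde h)\,\cI(\tilde MD')\,R(-\tilde h).
\]
On $\cN$ we have $\tilde MD'=D'(I+Y)$ with $Y=D'^{-1}(\tilde M-I)D'$. Lemma \ref{L:bdd} gives $\|Y\|_{\cA(\cN)}\lesssim\|\vec y(t)\|_{X^s}$. So Lemma \ref{L:RH} yields
\begin{equation}\label{step2}
\adj D=R(\tilde h)D'\tilde ZR(-\tilde h),\qquad\|\tilde h\|_{H^s}+\|\tilde Z-I\|_{\cA(\cO)}\lesssim\|\vec y(t)\|_{X^s}.
\end{equation}
Apply Lemma \ref{L:comp} to $0\xrightarrow{D'}S'$ and $y\xrightarrow{\adj D}u$. The integer $k$ does not depend on $t$, because $u(t)-u(0)$ and $S'(t)-S'(0)$ lie in $L^2$. Absorbing it in $S'$, we get
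\begin{equation}\label{final}
\|\vec u(t)-\vec S'(t)\|_{X^s}\lesssim\|\vec y(t)\|_{X^s}\qquad\text{for all }t .
\end{equation}
Together with \eqref{small}, this proves \eqref{main}.

\medskip
\emph{Step 3: general data.} Approximate $\vec u(0)-\vec S(0)$ in $X^s$ by $C_c^\infty$ data of norm at most $\eta$. Let $u_n$, $S_n'$, $D_n'$ be the corresponding objects, so that $D_n'=\cI(\Psi^0D_n'(0,0))$. Along a subsequence, $D'_n(0,0)$ converges to some $D_*\in\cD_N(K)$. By Lemma \ref{L:RH}, $D_n'\to D':=\cI(\Psi^0D_*)$ on $\cO$, locally uniformly in $(t,x)$.

The functions $S_n'(0)-S(0)$ are bounded in $L^2$, which bounds the ambiguity modulo $2\pi$ in \eqref{read}. So, along a further subsequence, $S_n'\to S'$ and $q_{S_n'}\to q_{S'}$ locally uniformly, where $0\xrightarrow{D'}S'$. Also $\vec u_n(t)-\vec u(t)\to0$ in $X^0$. Thus \eqref{main} passes to the limit by lower semicontinuity of the norm. \qed

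\begin{proof}[Proof of Corollary \ref{C:B}]
Apply Theorem \ref{MT} to $S=B$, using Lemma \ref{L:br}. The zeros of $d_B$ are simple, so $S'$ has spectrum $\{\mu_1',\bar\mu_1'\}$ with $|\mu_1'-\mu_1|\lesssim\eta$. Since $\vec S'(0)$ is close to $\vec B(0)$, Lemma \ref{L:br} gives $S'=B_{\beta',v'}(\cdot\,;x_1',x_2')$ with $|\beta'-\beta|+|v'-v|\lesssim\eta$.

Let $X(t)=v't-x_2'$ be the center of $S'$. Define $x_1(t)$ and $x_2(t)$ by
\[
x_2(t)=vt-X(t),\qquad\alpha(t-vX(t)+x_1(t))=\alpha'(t-v'X(t)+x_1').
\]
These functions are affine with slopes $O(\eta)$. With this choice the two breathers have the same center, and the same phase at the center. A centered breather is a smooth $X^s$-valued function of $(\beta,v)$ and of its phase, and it is periodic in the phase. So the two breathers differ by $O(\eta)$ in $X^s$, uniformly in $t$.
\end{proof}

\section{Instability below the threshold}\label{S:inst}

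We prove Theorem \ref{T:inst}. The idea is that a fast kink-antikink pair is small in $X^s$ at the moment of collision, and later opens a long plateau. A separating pair of solitons is also behind norm inflation for mKdV in \cite{HKV}.

Start from the kink-antikink solution \cite{La} and its Lorentz boosts:
\[
w(t,x)=4\arctan\frac{\sqrt2\sinh t}{\cosh(\sqrt2x)},\qquad w_\chi(t,x)=w(t\cosh\chi+x\sinh\chi,\;x\cosh\chi+t\sinh\chi).
\]
For $|t|\le|x|$, $w$ and its derivatives are $O(e^{-(\sqrt2-1)|x|})$. Let $s_+=\max(s,0)$. By scaling, $\|w_\chi(0)\|_{H^{s_+}}\lesssim(\cosh\chi)^{s_+-1/2}$ for $\chi\ge0$. Also $(\partial_t-\partial_x)w_\chi=e^{-\chi}(w_t-w_x)$, where the right side is evaluated at the boosted point. Hence
\begin{equation}\label{boost}
\|\vec w_\chi(0)\|_{X^{s_+}}\to0\qquad\text{as }\chi\to+\infty .
\end{equation}
For fixed $\chi$, we have $w_\chi(t,\xi-t\tanh\chi)\to2\pi$ as $t\to+\infty$, locally uniformly in $\xi$. For fixed $\chi$ and $t$, we have $w_\chi(t,x)\to0$ as $x\to+\infty$.

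Fix an integer $n>\Gamma/7$ and a large $\ell\ge1$. Fix $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Multiplication by $\zeta(x/L)$ is bounded on $X^{s_+}$, uniformly in $L\ge1$. So by \eqref{boost} we can choose $\chi$ such that
\[
\|\zeta(\cdot/L)\vec w_\chi(0)\|_{X^{s_+}}<\frac{\eta}{2n}\qquad\text{for all }L\ge1 .
\]
Next choose $T>0$ and intervals $I,I'$ of length $\ell$ such that $|w_\chi(T)-2\pi|<\frac14$ on $I$ and $|w_\chi(T)|<\frac14$ on $I'$. Then take $L>T+1$ with $I\cup I'\subset[-L+T,L-T]$.

By Lemma \ref{L:bdd}, $\vec S(0)-(2\pi k,0)\in(H^1\times L^2)(0,\infty)$ for some integer $k$. Put
\[
\vec z(x)=\sum_{j=1}^n\zeta\Big(\frac{x-a_j}L\Big)\big(\vec w_\chi(0,x-a_j)+(2\pi k,0)-\vec S(0,x)\big),\qquad a_j=a_0+5Lj .
\]
For $a_0$ large, $\|\vec z\|_{X^s}<\eta$. By finite speed of propagation, $u(T,x)=2\pi k+w_\chi(T,x-a_j)$ on $a_j+(I\cup I')$.

Suppose that $\|u(T)-\phi\|_{H^s}\le\Gamma$, with $\phi$ of finite energy. Each interval of length $\ell$ supports a nonnegative bump function with integral $1$ and $H^{-s}$ norm $O_s(\ell^{-1/2})$. If $\ell$ was chosen large in terms of $s$ and $\Gamma$, the average of $u(T)-\phi$ against it is less than $\frac14$ in absolute value. So $\phi>2\pi k+2\pi-\frac12$ somewhere in $a_j+I$, and $\phi<2\pi k+\frac12$ somewhere in $a_j+I'$. Between these two points,
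\[
\int\tfrac12\phi_x^2+1-\cos\phi\ge\int2\,|\phi_x\sin(\phi/2)|\ge8\cos\tfrac14>7 .
\]
Summing over $j$, the energy of $\phi$ exceeds $7n>\Gamma$. \qed

\section{Spectral analysis of the breather}\label{S:spec}

\subsection{Energy identities}
The following is a form of the classical trace formulas \cite{FT}.

\begin{lem}\label{L:trace}
Let $u\xrightarrow{D}y$, where $D\in\cD_2$ has spectrum $\{\mu_*,\bar\mu_*\}$ and determinant $d$. At $t=0$, assume that $\vec u,\vec y\in X^\infty$, that $D\to\diag(1,d)$ as $x\to-\infty$, and that $D\to\diag(d,1)$ as $x\to+\infty$. Then
\[
E[\vec u]-E[\vec y]=8\re(\mu_*+\mu_*^{-1}),\quad P[\vec u]-P[\vec y]=4\re(\mu_*-\mu_*^{-1}),\quad F[\vec u]-F[\vec y]=-\tfrac23\re(\mu_*^3+\mu_*^{-3}).
\]
\end{lem}

\begin{proof}
Equation \eqref{BT} for $\vec u$ has a unique formal solution $p=\sum_{k\ge1}p_k\mu^{-k}$. With $q=q_u$, its first terms are
\[
p_1=q,\qquad p_2=\sin u-2q_x,\qquad p_3=\tfrac16q^3-q\cos u-2\partial_xp_2 .
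\]
Let $\rho_u$ be the formal density \eqref{rho}. The coefficient of $\mu^{-1}$ in $\int\rho_u$ is $E+2P$. The coefficient of $\mu^{-3}$ is
\[
\mathcal J[u,u_t]=\int\tfrac18q^4-\tfrac12(2q_x-\sin u)^2-\tfrac12q^2\cos u .
\]
An integration by parts shows that $\mathcal J[u,u_t]+\mathcal J[-u,u_t]=-8F[\vec u]$.

The vector $n_u=(\cos\frac p2,\sin\frac p2)^T$ satisfies $\partial_xn_u=(U_u-\frac\kappa2+\frac14\rho_u)n_u$, and the angular part of this equation is \eqref{BT}. By \eqref{dress} and the uniqueness of $p$, we have $Dn_y=fn_u$ for a formal scalar series $f=1+O(\mu^{-1})$. It follows that $\rho_u-\rho_y=-4\partial_x\log f$. The limits of $f$ at $-\infty$ and $+\infty$ are $1$ and $d$. Hence
\[
\int\rho_u-\int\rho_y=-4\log d=16\re(\mu_*)\,\mu^{-1}+\tfrac{16}3\re(\mu_*^3)\,\mu^{-3}+\cdots .
\]

Next, $R(-u/2)D(1/\mu)R(y/2)$ satisfies the first equation in \eqref{dress} for the pairs $(-u,u_t)$ and $(-y,y_t)$. It equals $I$ at $\mu=\infty$, by \eqref{read} and the limits of $D$, and its spectrum is $\{\mu_*^{-1},\bar\mu_*^{-1}\}$. So the same identity holds for these pairs, with $\mu_*^{-1}$ in place of $\mu_*$. Adding and subtracting the two identities proves the lemma.
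\end{proof}

Fix a breather $B$, with $\mu_1=(1-v)(\beta+i\alpha)$ and with $a,b$ as in \eqref{H}. Lemma \ref{L:trace} gives
\begin{equation}\label{trH}
\cH[\vec u]=\cH[\vec y]+2\re\mathfrak h(\mu_*),\qquad\mathfrak h(\mu)=-\tfrac13(\mu^3+\mu^{-3})+4a(\mu+\mu^{-1})+2b(\mu-\mu^{-1}).
\end{equation}
Using $|\mu_1|=\gamma(1-v)$ and $\re\mu_1^2=(1-v)^2(2\beta^2-\gamma^2)$, one checks that
\[
\mathfrak p(z):=z^3-(4a+2b)z^2+(4a-2b)z-1=(z-\mu_1^2)(z-\bar\mu_1^2)(z-|\mu_1|^{-4}).
\]
This factorization has two consequences. First, $\mathfrak h'(\mu)=-\mu^{-4}\mathfrak p(\mu^2)$ and $\mu_1^2\notin\R$, so
\begin{equation}\label{saddle}
\mathfrak h'(\mu_1)=0,\qquad\mathfrak h''(\mu_1)\ne0 .
\end{equation}

Second, the quadratic part of $\cH$ at zero is
\[
\tfrac12\int(\xi^2+\tfrac14+a)\,\omega\,d\xi+\tfrac b2\int y_1\partial_xy_0\,dx\ \ge\ \tfrac12\int\Big(\xi^2+\tfrac14+a-\frac{|b\xi|}{2\langle\xi\rangle}\Big)\omega\,d\xi .
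\]
With $\xi=\sinh\tau$ we have $4\langle\xi\rangle(\xi^2+\frac14+a)+2b\xi=-\frac12e^{-3\tau}\mathfrak p(-e^{2\tau})$, which is positive for every real $\tau$. Therefore
\begin{equation}\label{coer}
\cH[\vec y]\simeq\|\vec y\|_{X^2}^2\qquad\text{for small }\vec y\in X^2 .
\end{equation}

\subsection{Proof of Theorem \ref{T:spec}}
Let $\vec z\in C_c^\infty\times C_c^\infty$. Apply Steps 1 and 2 of Section \ref{S:main}, with $s=2$, to the data $\vec B(0)+\ve\vec z$, where $\ve>0$ is small. We obtain $D$, a small datum $\vec y_\ve$ and a breather $B_\ve$ with spectrum $\{\mu_\ve,\bar\mu_\ve\}$, such that
\[
\|\vec y_\ve\|_{X^2}+|\mu_\ve-\mu_1|=O(\ve),\qquad\|\vec B+\ve\vec z-\vec B_\ve\|_{X^2}\lesssim\|\vec y_\ve\|_{X^2}.
\]

We check that Lemma \ref{L:trace} applies. By Lemma \ref{L:bdd}, the limit points of $D$ as $x\to\pm\infty$ are diagonal elements of $\cD_2$. Their entries are real and the spectrum is not, so they are $\diag(1,d)$ or $\diag(d,1)$. For the matrix $A$ of any breather, Lemma \ref{L:br} shows that the limits are those required in Lemma \ref{L:trace}. By \eqref{step1}, the same is true of $D$.

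The map $\mu\mapsto(8\re(\mu+\mu^{-1}),4\re(\mu-\mu^{-1}))$ equals $(16\beta,-8\beta v)$ in the parameters of Lemma \ref{L:br}, so it is a local diffeomorphism. Also $E[\vec y_\ve]$ and $P[\vec y_\ve]$ are $O(\ve^2)$. Hence Lemma \ref{L:trace} gives
\[
\mu_\ve=\mu_1+\ve\lambda(\vec z)+O(\ve^2),
\]
where $\lambda:X^2\to\mathbb C$ is a bounded real-linear combination of the differentials of $E$ and $P$ at $\vec B$. Write $\sqrt{\mathfrak h''(\mu_1)}\,\lambda=\lambda_++i\lambda_-$. By \eqref{trH} and \eqref{saddle},
\[
\cH[\vec B+\ve\vec z]-\cH[\vec B]=\cH[\vec y_\ve]+\ve^2(\lambda_+^2-\lambda_-^2)+O(\ve^3).
\]
The right side is $O(\ve^2)$. So $\vec B$ is critical for all values of the shifts, and $\cK\subset\ker\cL$. By \eqref{coer},
\begin{equation}\label{low}
\langle\cL\vec z,\vec z\rangle+4\lambda_-(\vec z)^2\gtrsim\limsup_{\ve\to0}\ve^{-2}\|\vec y_\ve\|_{X^2}^2+|\lambda(\vec z)|^2 .
\end{equation}

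For $s=2$, the functions $h$ and $\tilde h$ in \eqref{step1} and \eqref{step2} are $O(\ve)$ in $L^\infty$. So $D'=\adj A+O(\ve)$ at $(t,x)=(0,0)$, uniformly on $i\R$ and hence on $\HH$. The ranges of the rank one matrices $D'(\mu_\ve)$ and $\adj A(\mu_1)$ are then $O(\ve)$ apart. By Lemma \ref{L:br}, the shifts of $B_\ve$ can be taken within $O(\ve)$ of those of $B$. Taylor's formula now gives
\[
\dist_{X^2}(\ve\vec z,\cK)\lesssim\|\vec y_\ve\|_{X^2}+|\mu_\ve-\mu_1|+O(\ve^2).
\]
Combining this with \eqref{low} and using density, we obtain
\[
\langle\cL\vec z,\vec z\rangle\ge c\,\dist_{X^2}(\vec z,\cK)^2-4\lambda_-(\vec z)^2\qquad\text{for all }\vec z\in X^2,
\]
where $c>0$ depends only on $\beta$ and $v$.

Thus $\langle\cL\vec z,\vec z\rangle\ge c\|\vec z\|^2_{L^2\times L^2}$ on the subspace $\cK^\perp\cap\ker\lambda_-$, which has codimension at most three. So the spectral subspace of $\cL$ for $(-\infty,c)$ has dimension at most three, and it contains the plane $\cK$.

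On the other hand, along the family of breathers $\cH$ equals $2\re\mathfrak h(\mu)$, which has a nondegenerate saddle at $\mu_1$ by \eqref{saddle}. Hence $\cL$ has a negative direction. The spectrum of $\cL$ below $c$ therefore consists of one simple negative eigenvalue and of the eigenvalue $0$, with eigenspace $\cK$. Finally, up to a translation in $x$, the operator $\cL$ depends on a single shift, continuously and periodically. So the negative eigenvalue stays away from zero. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. A. Alejo and C. Mu\~noz, \emph{Dynamics of complex-valued modified KdV solitons with applications to the stability of breathers}, Anal. PDE 8 (2015), 629--674; arXiv:1308.0998.

\bibitem{AMP} M. A. Alejo, C. Mu\~noz and J. M. Palacios, \emph{On the variational structure of breather solutions}, arXiv:1309.0625.

\bibitem{CLL} G. Chen, J. Liu and B. Lu, \emph{Long-time asymptotics and stability for the sine-Gordon equation}, arXiv:2009.04260.

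\bibitem{CL} G. Chen and J. L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, arXiv:2411.07004.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian methods in the theory of solitons}, Springer, 1987.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024).

\bibitem{HPW} D. B. Henry, J. F. Perez and W. F. Wreszinski, \emph{Stability theory for solitary-wave solutions of scalar field equations}, Comm. Math. Phys. 85 (1982).

\bibitem{HW} A. Hoffman and C. E. Wayne, \emph{Orbital stability of localized structures via B\"acklund transformations}, arXiv:1211.2836.

\bibitem{KV} R. Killip and M. Vi\c san, \emph{Orbital stability of KdV multisolitons in $H^{-1}$}, Comm. Math. Phys. 389 (2022).

\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).

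\bibitem{KT1} H. Koch and D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).

\bibitem{KT2} H. Koch and D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, Publ. Math. IH\'ES 139 (2024).

\bibitem{KY} H. Koch and D. Yu, \emph{Asymptotic stability of the sine-Gordon kinks under perturbations in weighted Sobolev norms}, arXiv:2308.07679.

\bibitem{La} G. L. Lamb, \emph{Elements of soliton theory}, Wiley, 1980.

\bibitem{LS} J. L\"uhrmann and W. Schlag, \emph{Asymptotic stability of the sine-Gordon kink under odd perturbations}, arXiv:2106.09605.

\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003).

\bibitem{MiP} T. Mizumachi and D. Pelinovsky, \emph{B\"acklund transformation and $L^2$-stability of NLS solitons}, Int. Math. Res. Not. (2012).

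\bibitem{MP} C. Mu\~noz and J. M. Palacios, \emph{Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 977--1034.

\bibitem{TU} C.-L. Terng and K. Uhlenbeck, \emph{B\"acklund transformations and loop group actions}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, \emph{Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II}, Funct. Anal. Appl. 13 (1979).

\end{thebibliography}

\end{document}
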